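# Representations of $\mathrm{GL}_n(\mathbb C)$ distinguished by a real form: beyond the generic and unitary spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real form $H$ of $\mathrm{GL}_n(\mathbb C)$ we classify all irreducible $H$-distinguished representations with regular infinitesimal character. For $H=\mathrm{GL}_n(\mathbb R)$ the answer is a parity condition on a Robinson–Schensted shape. With no hypothesis on the infinitesimal character, we prove that an irreducible representation is distinguished by the quasi-split unitary group if and only if it is Galois invariant. This is the archimedean case of a conjecture of Jacquet. The main tool is a Hodge structure on spaces of periods, defined for every complex reductive group.

## 1. Introduction

Let $G_n=\mathrm{GL}_n(\mathbb C)$, and let $H$ be one of its real forms $\mathrm{GL}_n(\mathbb R)$, $\mathrm{GL}_{n/2}(\mathbb H)$, $\mathrm U(p,q)$. A Casselman–Wallach representation $\pi$ is *distinguished* if $\operatorname{Hom}_H(\pi,\mathbb C)\neq0$.

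An irreducible $\pi$ has a Langlands parameter $\bigoplus_{i=1}^n z^{a_i}\bar z^{b_i}$ with $a_i-b_i\in\mathbb Z$. Its infinitesimal character is the pair of multisets $\{a_i\},\{b_i\}$. It is *regular* if neither multiset has a repeated entry.

Put $c_i=b_i$ if $H=\mathrm U(p,q)$, and $c_i=-b_i$ otherwise. Let $\pi^t$ be obtained by replacing each pair $(a_i,c_i)$ by $(c_i,a_i)$. Thus $\pi^t=\bar\pi$ for unitary groups, and $\pi^t=\bar\pi^\vee$ otherwise. Call $\pi$ *symmetric* if $\pi^t\cong\pi$, and call a pair *diagonal* if $a_i=c_i$. For symmetric $\pi$, let $2k(\pi)$ be the number of non-diagonal pairs.

### Previous results

An irreducible distinguished $\pi$ is symmetric ([Ke], [FLO]; see [Gl] for all complex groups). It also satisfies the following conditions.

* For $\mathrm{GL}_n(\mathbb R)$, each pair $(a,a)$ with $a\in\frac12+\mathbb Z$ has even multiplicity (Kemarsky [Ke]).
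* For $\mathrm{GL}_{n/2}(\mathbb H)$, each diagonal pair has even multiplicity [Q].
* For $\mathrm U(p,q)$, one has $k(\pi)\le\min(p,q)$ (Feigon–Lapid–Offen, with an appendix by Aizenbud–Lapid [FLO]).

These conditions come from standard modules. The hard question is whether a period on a standard module descends to the Langlands quotient.

For $\mathrm{GL}_n(\mathbb R)$, Pattanayak, Wu and Zhang [PWZ] classified the distinguished representations that are generic or unitary. For $\mathrm{GL}_{n/2}(\mathbb H)$, the distinguished standard modules are classified in [Q]. For unitary groups, Jacquet conjectured that Galois invariance is sufficient for distinction by some unitary group; see [Ja], [FLO], [BP]. This was known for special classes, such as generic and unitary representations [FLO].

### New results

For $\xi\in\mathbb C/\mathbb Z$, consider the pairs $(a_i,b_i)$ with $a_i\in\xi$. A *chain* is a sequence of them along which both $a$ and $b$ strictly decrease. Let $\mu_\xi(\pi)$ be the partition whose first $j$ parts add up to the largest size of a union of $j$ chains. For a product of unitary characters, the partitions $\mu_\xi$ list the block sizes.

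Call the even parts of $\mu_0(\pi)$ and the odd parts of $\mu_{1/2}(\pi)$ *bad*.

**Theorem A.** *Let $H=\mathrm{GL}_n(\mathbb R)$ and let $\pi$ be irreducible.*

1. *If $\pi$ is symmetric and has no bad part, it is distinguished.*
2. *If $\pi$ is distinguished, every bad part has even multiplicity.*
3. *If $\pi$ has regular infinitesimal character, it is distinguished if and only if it is symmetric and has no bad part.*

**Theorem B.** *Let $\pi$ be irreducible.*

1. *$\pi$ is distinguished by $\mathrm U(\lceil n/2\rceil,\lfloor n/2\rfloor)$ if and only if $\pi\cong\bar\pi$.*
2. *If $\pi$ has regular infinitesimal character, it is distinguished by $\mathrm U(p,q)$ if and only if $\pi\cong\bar\pi$ and $k(\pi)\le\min(p,q)$.*

**Theorem C.** *An irreducible $\pi$ with regular infinitesimal character is distinguished by $\mathrm{GL}_{n/2}(\mathbb H)$ if and only if it is symmetric and has no diagonal pair.*

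For example, let $n$ be even. Of the $n!$ irreducible representations with trivial infinitesimal character, exactly $(n-1)!!$ are $\mathrm{GL}_n(\mathbb R)$-distinguished. Only $2^{n/2-1}$ of these are generic or unitary.

At singular infinitesimal character the classification is complete only for the quasi-split unitary group. In particular, Theorem A does not decide the singular case in which bad parts occur, all with even multiplicity. By [PWZ] both answers occur there, even for the same partitions. Theorem B(2) is false without regularity (Example 5.1).

## 2. Periods and weights

In this section $G$ is any connected complex reductive group and $H$ is a real form. Let $\theta$ be the Cartan involution of $H$, extended algebraically to $G$, and put $K=G^\theta$. The complexification of $G$ is $G\times G$. In it, the maximal compact subgroup complexifies to the diagonal, and $H$ complexifies to $H_{\mathbb C}=\{(g,\theta g)\}$. Put $\mathfrak h=\operatorname{Lie}H_{\mathbb C}$.

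Let $X$ be a Harish-Chandra module, always of finite length, and let $\chi$ be a character of $H/H^0=K/K^0$. By automatic continuity [BD], the continuous $(H,\chi)$-equivariant functionals on the globalization of $X$ are the $\chi$-equivariant functionals on $X/\mathfrak hX$. We call them *$\chi$-periods*. If $X$ has a nonzero $\chi$-period, so does one of its composition factors.

Let $\mathcal B$ be the flag variety, $d=\dim\mathcal B$, and $Z=\mathcal B\times\mathcal B$. Beilinson–Bernstein localization identifies Harish-Chandra modules of trivial infinitesimal character with $G$-equivariant perverse sheaves on $Z$. We use the same letter for both.

The $G$-orbits $Z_w$ are indexed by the Weyl group, whose longest element is $w_0$. Let $\Delta_w$, $\nabla_w$, $L_w$ be the $!$-, $*$- and intermediate extensions of the constant perverse sheaf on $Z_w$. Thus $\Delta_w$ is a standard module with Langlands quotient $L_w$, and $L_{w_0}$ is the trivial representation.

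We regard these sheaves as mixed Hodge modules [Sa]. We allow formal half Tate twists and normalize all three to have weight $0$ on $Z_w$. Write $\{m\}=[m](m/2)$. Put
$$\Omega=\{(x,y)\in Z: y\text{ is opposite to }\theta x\},\qquad S_w=\{x\in\mathcal B:(x,\theta x)\in Z_{ww_0}\}.$$
For $x\in S_w$, choose a $\theta$-stable maximal torus $A$ in the Borel subgroup $B_x$. The number $r(w)=\dim A^\theta$ depends only on $w$.

**Theorem D.**

1. *For $X$ of trivial infinitesimal character, there is a natural $K$-equivariant isomorphism $X/\mathfrak hX\cong \mathrm H^0(\Omega,X)$.*
2. *The dimension of the space of $\chi$-periods of $\Delta_w$ is the number of orbits $Kx\subset S_w$ for which $\chi=\det\operatorname{Ad}_{\mathfrak k}$ on $A^\theta$. If $S_w\ne\emptyset$, then $\mathrm H^0(\Omega,\Delta_w)$ is pure of weight $\operatorname{rk}K-r(w)$.*
3. *Suppose a quotient $M$ of $\Delta_w$ has a $\chi$-period that does not factor through $L_w$. Then $M$ has a composition factor $L_u$ with a nonzero $\chi$-period and with $r(u)<r(w)$.*

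Part (1) is in the spirit of [BFO] and [CY], where the long intertwining functor links Harish-Chandra bimodules to character sheaves. The use of weights on standard modules goes back to [BB].

*Proof of (1).* Let $R=\Gamma(Z,\mathcal D_Z)=U_0\otimes U_0$, where $U_0$ is the quotient of $U(\mathfrak g)$ at the trivial central character. The variety $\Omega$ is a single $H_{\mathbb C}$-orbit whose stabilizer is a maximal torus. So it is affine and has an invariant volume form $\eta$. Let $\Lambda$ be the right $R$-module of algebraic top forms on $\Omega$. We claim that
$$R/\mathfrak hR\longrightarrow\Lambda,\qquad u\mapsto\eta u,$$
is bijective. As $H_{\mathbb C}$-modules the two sides are $U_0$ and $\mathcal O(\Omega)$. By Kostant's theorem these have the same finite multiplicities. So it suffices to prove surjectivity.

Let $\int:\Lambda\to\mathbb C\eta$ be the projection onto the invariants. It kills $\Lambda\mathfrak h$. Since $\mathfrak h$ generates the vector fields over $\mathcal O(\Omega)$, it kills all Lie derivatives. Hence $(\beta,\varphi)\mapsto\int\varphi\beta$ is an $R$-invariant pairing of $\Lambda$ with $\mathcal O(\Omega)$. By the Peter–Weyl theorem it is perfect on isotypic components.

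If $\eta R\neq\Lambda$, the annihilator of $\eta R$ is therefore a nonzero $R$-submodule of $\mathcal O(\Omega)$. It localizes to a nonzero $\mathcal D_Z$-submodule of the direct image of $\mathcal O_\Omega$. Such a submodule meets the simple module $\mathcal O_Z$, and so contains it. Then the function $1$ annihilates $\eta$, which is false. This proves the claim.

For a coherent $\mathcal D_Z$-module $\mathcal M$, the rule $m\mapsto\eta\otimes m$ gives a natural map
$$\Gamma(Z,\mathcal M)/\mathfrak h\Gamma(Z,\mathcal M)\longrightarrow\Lambda\otimes_{\mathcal D(\Omega)}\mathcal M(\Omega).$$
Both sides are right exact in $\mathcal M$, and the map is bijective for $\mathcal M=\mathcal D_Z$. So it is always bijective. The target is the top de Rham cohomology of $\mathcal M|_\Omega$. For the regular holonomic module attached to $X$, this is $\mathrm H^0(\Omega,X)$.

*Proof of (2).* Convolution of equivariant complexes on $Z$ is
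$$X*Y=p_{13*}(p_{12},p_{23})^!(X\boxtimes Y)\{d\}.$$
We use the standard relations $\Delta_w*\nabla_{w^{-1}}=\Delta_1$, and $\nabla_u*\nabla_{u'}=\nabla_{uu'}$ when lengths add. With $v=ww_0$, they give $\Delta_w*\nabla_{w_0}=\nabla_v$.

For an automorphism $g$ of $\mathcal B$, put $\gamma_g(x)=(x,gx)$, and define $\Omega_g$ like $\Omega$ with $g$ in place of $\theta$. The sheaf $\nabla_{w_0}\{2d\}$ is the $*$-extension of the dualizing complex $\omega$ of the open orbit. So base change gives
$$R\Gamma\big(\mathcal B,\gamma_g^!(X*\nabla_{w_0})\big)\cong R\Gamma(\Omega_g,X)\{-d\}.\tag{2.1}$$
Take $g=\theta$ and $X=\Delta_w$. By base change again, $\gamma_\theta^!\nabla_v$ is the $*$-extension of $\omega_{S_w}\{-d-\ell(v)\}$. Hence, $K$-equivariantly,
$$R\Gamma(\Omega,\Delta_w)\cong R\Gamma(S_w,\omega_{S_w})\{-\ell(v)\}.$$

If $S_w$ is nonempty, it is the fixed locus of the involution $(x,y)\mapsto(\theta y,\theta x)$ of the homogeneous space $Z_v$. So it is smooth, and its $K$-orbits are open and closed in it.

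Let $O=Kx$ be one of these orbits. Write $r=r(w)$, and let $\mathfrak n$ be the nilradical of $\operatorname{Lie}B_x$. The stabilizer of $x$ in $K$ is $A^\theta$ times a unipotent group of dimension $e=\dim(\mathfrak n\cap\theta\mathfrak n)^\theta$. Consider
$$\mathfrak g=\mathfrak a\oplus(\mathfrak n\cap\theta\mathfrak n)\oplus(\mathfrak n^-\cap\theta\mathfrak n^-)\oplus(\mathfrak n\cap\theta\mathfrak n^-)\oplus(\mathfrak n^-\cap\theta\mathfrak n).$$
The second and third summands are dual as $\theta$-modules. The last two have dimension $\ell(v)$ and are exchanged by $\theta$. Thus $\dim K=r+2e+\ell(v)$ and $\dim O=e+\ell(v)$. Putting $N=\dim K-r=2\dim O-\ell(v)$, we get
$$\mathrm H^0(\Omega,\Delta_w)\cong\bigoplus_{O\subset S_w}\mathrm H^N(O)(N/2).$$

The orbit $O$ is homotopy equivalent to the compact form of $K/A^\theta$, a closed manifold of dimension $N$. So $\mathrm H^N(O)$ is the representation of $K/K^0$ induced from the orientation character $\det\operatorname{Ad}_{\mathfrak k}$ of the image of $A^\theta$. This gives the dimension formula.

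The top nonzero cohomology of a connected reductive group has weight equal to its dimension plus its rank. The fibration of $K^0$ by the torus $(A^\theta)^0$ then shows that $\mathrm H^N(O)$ has weight $\dim K+\operatorname{rk}K-2r$. Subtracting $N$ gives $\operatorname{rk}K-r$.

*Proof of (3).* Let $W_\bullet$ be the weight filtration of $\Delta_w$, so that $\Delta_w/W_{-1}=L_w$. Pull the period back to a functional $\psi$ on $\Delta_w$. Let $m\ge1$ be maximal with $\psi(W_{-m})\ne0$.

The orbits $Z_u$ are simply connected. Hence $W_{-m}/W_{-m-1}=\bigoplus_uL_u\otimes V_u$, where the $V_u$ are pure Hodge structures of weight $-m$. The functional $\psi$ is nonzero on some $L_u\otimes V_u$. So $L_u$ has a nonzero $\chi$-period. It occurs in $M$ because $\psi$ factors through $M$.

By (1), the morphism of mixed Hodge structures
$$\mathrm H^0(\Omega,L_u)\otimes V_u\longrightarrow \mathrm H^0(\Omega,\Delta_w/W_{-m-1})$$
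is nonzero, and $\mathrm H^0(\Omega,-)$ is right exact. By (2), the source is therefore pure of weight $\operatorname{rk}K-r(u)-m$, and the target is pure of weight $\operatorname{rk}K-r(w)$. Hence $r(u)=r(w)-m$. ∎

## 3. Trivial infinitesimal character for $\mathrm{GL}_n$

From now on $G=G_n$. The parameter of $L_w$ matches the $a$-entries with the $b$-entries by the permutation $ww_0$. Other conventions change this permutation by inversion or by conjugation by $w_0$, which does not affect what follows. The classical description of $K$-orbits on $\mathcal B$ [RS] gives this table, where $k=k(L_w)$.

| $H$ | $K$ | $S_w\ne\emptyset$ if and only if | $r(w)$ |
|---|---|---|---|
| $\mathrm U(p,q)$ | $\mathrm{GL}_p\times\mathrm{GL}_q$ | $L_w$ is symmetric and $k\le\min(p,q)$ | $n-k$ |
| $\mathrm{GL}_{n/2}(\mathbb H)$ | $\mathrm{Sp}_n$ | $L_w$ is symmetric and $k=n/2$ | $n/2$ |
| $\mathrm{GL}_n(\mathbb R)$ | $\mathrm O_n$ | $L_w$ is symmetric | $k$ |

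In the last row, $A^\theta=\mathrm O_1^{\,n-2k}\times\mathrm{SO}_2^{\,k}$ and $\det\operatorname{Ad}_{\mathfrak k}=\det^{n-1}$.

**Proposition 3.1.** *If $X$ has trivial infinitesimal character, then $\dim\operatorname{Hom}_{\mathrm U(n-q,q)}(X,\mathbb C)$ is non-decreasing in $q$ for $0\le q\le n/2$.*

*Proof.* Define $\alpha:G\times\mathcal B\to Z$ by $\alpha(g,x)=(x,gx)$, and let $\mathrm{pr}$ be the projection to $G$. Let $\mathcal C$ be the Verdier dual of $\mathrm{pr}_*\alpha^!(X*\nabla_{w_0})[d]$. By (2.1), the stalk $\mathcal C_g$ is dual to $R\Gamma(\Omega_g,X)$. Since $\Omega_g$ is affine, this stalk lies in degrees $\ge0$. By Theorem D(1), the multiplicity in question is $\dim\mathrm H^0(\mathcal C_s)$, where $s=\operatorname{diag}(1^{n-q},(-1)^q)$.

The complex $\mathcal C$ is an iterated extension of shifts of the complexes $\mathrm{pr}_!\alpha^*\Delta_w$. So its perverse constituents are unipotent character sheaves. For $\mathrm{GL}_n$ these are, up to shift, the summands $I_\rho$ of the Grothendieck–Springer sheaf $\bigoplus_{\rho\in\operatorname{Irr}\mathfrak S_n}\rho\otimes I_\rho$ [Lu].

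The stalk of that sheaf at $g$ is $\mathrm H^*(\mathcal B^g)$. Thus each $I_\rho$ has stalks in even degrees $\geq0$. It is a nonzero local system in degree $0$ on the regular semisimple set. Also
$$\dim\mathrm H^0(I_{\rho,s})=\dim\rho^{\mathfrak S_{n-q}\times\mathfrak S_q}.$$

Perverse truncation and composition series filter $\mathcal C$ with subquotients $I_\rho[-j]$. Restricting to the regular semisimple set shows that $j\geq0$. The terms with $j>0$ do not contribute to $\mathrm H^0(\mathcal C_s)$. By evenness, the terms with $j=0$ contribute additively. So
$$\dim\mathrm H^0(\mathcal C_s)=\sum_\rho m_\rho\dim\rho^{\mathfrak S_{n-q}\times\mathfrak S_q},$$
with integers $m_\rho\ge0$ independent of $q$. By Young's rule, the last dimension is $1$ if $\rho=(n-j,j)$ with $j\le q$, and $0$ otherwise. ∎

**Proposition 3.2.** *Let $L_w$ be symmetric with respect to the real form in question.*

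1. *If $k(L_w)\le\min(p,q)$, then $L_w$ is $\mathrm U(p,q)$-distinguished.*
2. *If $L_w$ has no diagonal pair, it is distinguished by both $\mathrm{GL}_{n/2}(\mathbb H)$ and $\mathrm{GL}_n(\mathbb R)$.*

*Proof.* (1) Put $k=k(L_w)$ and first take $H=\mathrm U(n-k,k)$. By Theorem D(2), $\Delta_w$ has a nonzero period, and every distinguished $L_u$ has $r(u)\ge n-k=r(w)$. By Theorem D(3), the period descends to $L_w$. Now apply Proposition 3.1.

(2) Here $n$ is even. For both groups, Theorem D(2) says that $\Delta_u$ is distinguished exactly when $L_u$ is symmetric with no diagonal pair. All such $u$ have $r(u)=n/2$. Apply Theorem D(3). ∎

## 4. Translation functors and tableaux

### Combinatorics

We use standard facts about the RSK correspondence and crystals [St], [BS].

For $\pi$ irreducible and $\xi\in\mathbb C/\mathbb Z$, list the pairs $(a,b)$ with $a\in\xi$ by decreasing $b$, breaking ties by increasing $a$. Let $P_\xi(\pi)$ be the insertion tableau of the resulting word of $a$'s. By Greene's theorem its column lengths are the parts of $\mu_\xi(\pi)$.

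Put $P'_\xi(\pi)=P_\xi(\pi^t)$. These are the recording tableaux if $c=-b$, and their evacuations if $c=b$. So the tableaux $P_\xi$ and $P'_\xi$ determine $\pi$, and $\pi$ is symmetric exactly when $P_\xi=P'_\xi$ for all $\xi$.

Call $\xi$ *self-paired* if $H$ is unitary or $\xi\in\{0,\frac12\}$. Each semistandard tableau $T$ with entries in a self-paired class is the tableau of a unique symmetric representation $\pi_T$. We call $T$ distinguished if $\pi_T$ is.

Recall the crystal operators. In the row reading word of a tableau, bracket each $i+1$ with a later $i$, as with parentheses. The operator $e_i$ changes the leftmost unbracketed $i+1$ to $i$. The operator $f_i$ changes the rightmost unbracketed $i$ to $i+1$. Each gives $0$ if there is no such letter. Write $e_i^{\max}$ and $f_i^{\max}$ for their highest powers that do not give $0$.

### Representation-theoretic facts

Let $V=\mathbb C^n$. For $i\in\mathbb C$, let $F_i$ be the summand of $V\otimes-$ that changes one $a$-entry of the infinitesimal character from $i$ to $i+1$. Let $E_i$ be the summand of $V^*\otimes-$ that does the reverse.

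Define $F_i'$ and $E'_i$ in the same way for the $c$-entries. Here $V$ is replaced by $V'=\bar V$ if $H$ is unitary, and by $V'=\bar V^*$ otherwise. In all cases
$$V'|_H\cong V^*|_H.\tag{4.1}$$

We use the following known facts. Facts (T1)–(T4) are transported from category $\mathcal O$ by the Bernstein–Gelfand equivalence [BG].

**(T1)** The functors are exact, $E_i$ and $F_i$ are biadjoint, and primed functors commute with unprimed ones. On Grothendieck groups, $E_i$ and $F_i$ satisfy the $\mathfrak{sl}_2$ relations and are derivations for parabolic induction $\times$. The same holds for $E'_i$ and $F'_i$.

**(T2)** ([CR, §§5, 7.4], [BK, Ch. 4].) Let $\pi$ be irreducible, let $i\in\xi$, and let $m$ be maximal with $e_i^mP_\xi(\pi)\neq0$. Then $E_i^{m+1}\pi=0$. Moreover $E_i^m\pi$ is a nonzero multiple of the irreducible representation obtained by applying $e_i^m$ to $P_\xi$ and keeping all other tableaux. The same holds for $F_i$ and $f_i$, and for the primed functors and $P'_\xi$.

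**(T3)** ([BV].) Suppose all $a_i$ lie in $\xi$. The annihilator of $\pi$ in either copy of $U(\mathfrak g)$ has as associated variety the closure of the nilpotent orbit whose Jordan blocks are the rows of $P_\xi(\pi)$. In particular, for an irreducible product of characters, the column lengths are the block sizes.

**(T4)** ([Hu, Ch. 7–8].) Let $L$ be irreducible with $a$-entries and $c$-entries $1,\dots,n$, and suppose $E_iL\ne0$. Let $L'$ be obtained by exchanging the $a$-entries $i$ and $i+1$. Let $\Delta,\Delta'$ be the standard modules of $L,L'$, and put $\Theta=F_iE_i$. The counit gives an exact sequence
$$0\to\Delta'\to\Theta\Delta\to\Delta\to0.$$
The kernel of the counit $\Theta L\to L$ contains $L$ with semisimple quotient. This last statement is Vogan's form of the Kazhdan–Lusztig conjecture.

**(I1)** An irreducible $\pi$ is the product of the representations $\pi_\xi$, where $\pi_\xi$ has the pairs with $a\in\xi$.

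**(I2)** A product of distinguished representations is distinguished; for unitary groups the signatures add. Also $\sigma\times\bar\sigma^\vee$ is distinguished by $\mathrm{GL}_{2m}(\mathbb R)$ and by $\mathrm{GL}_m(\mathbb H)$, for every irreducible representation $\sigma$ of $G_m$. These are the usual closed-orbit and open-orbit periods; see [CD], [FLO], [MOY], [PWZ].

### Distinction passes to the ends of crystal strings

**Lemma 4.1.** *There are isomorphisms*
$$\operatorname{Hom}_H(F'_iX,\mathbb C)\cong\operatorname{Hom}_H(E_iX,\mathbb C),\qquad\operatorname{Hom}_H(E'_iX,\mathbb C)\cong\operatorname{Hom}_H(F_iX,\mathbb C).$$

*Proof.* We may assume that $X$ has a generalized infinitesimal character, with multisets of entries $\mathbf a$ and $\mathbf c$. By (4.1),
$$\bigoplus_j\operatorname{Hom}_H(F'_jX,\mathbb C)\cong\bigoplus_j\operatorname{Hom}_H(E_jX,\mathbb C).$$
A distinguished module has a symmetric composition factor. So on either side the $j$-th term vanishes unless $\mathbf a-\mathbf c=\{j+1\}-\{j\}$. At most one $j$ satisfies this equation. The second isomorphism is proved in the same way. ∎

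**Lemma 4.2.** *Let $\pi$ be irreducible and distinguished, and let $i\in\xi$. The symmetric representation obtained by applying $e_i^{\max}$ or $f_i^{\max}$ to $P_\xi(\pi)$ is distinguished.*

*Proof.* We treat $e_i^{\max}=e_i^m$; the other case is identical. Let $\sigma$ be the new representation. By (T2) it embeds in $E_i'^{\,m}E_i^m\pi$. By adjunction, $\pi$ is a quotient of $F_i'^{\,m}F_i^m\sigma$, which is therefore distinguished.

Applying Lemma 4.1 $m$ times shows that $E_i^mF_i^m\sigma$ is distinguished. Since $E_i\sigma=0$, the $\mathfrak{sl}_2$ relations show that all composition factors of this module equal $\sigma$. ∎

Let $T^\circ$ be the standardization of $T$, in which equal entries are numbered from left to right. We fill it with consecutive elements of the same class. The starting point does not matter, since an integer shift is a twist by a character trivial on $H$.

**Corollary 4.3.** *If $T^\circ$ is distinguished, so is $T$. The converse holds if $T$ has distinct entries.*

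*Proof.* Take the entries of $T^\circ$ larger than those of $T$. Starting with the smallest, lower each entry one step at a time to its value in $T$. Each step is an operator $e_i^{\max}$. If $T$ has distinct entries, each step is undone by $f_i^{\max}$. ∎

## 5. Proofs of Theorems B and C

The necessity statements were recalled in §1. Let $\pi$ be symmetric.

*Theorem B.* Write $\pi_\xi=\pi_T$, a representation of $G_{n_\xi}$, and put $k_\xi=k(\pi_{T^\circ})\le n_\xi/2$. Up to a power of $|\det|$, which is trivial on unitary groups, $\pi_{T^\circ}$ has trivial infinitesimal character. By Proposition 3.2(1) and Corollary 4.3, $\pi_\xi$ is distinguished by $\mathrm U(n_\xi-q,q)$ whenever $k_\xi\le q\le n_\xi-k_\xi$.

By (I1) and (I2), $\pi$ is distinguished by $\mathrm U(n-q,q)$ whenever
$$\sum_\xi k_\xi\le q\le n-\sum_\xi k_\xi.$$
This range contains $\lfloor n/2\rfloor$, which proves (1). In the regular case $\sum k_\xi=k(\pi)$, which proves (2). ∎

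*Theorem C.* The character $\det/|\det|$ is trivial on quaternionic groups and shifts all entries by $\frac12$. So Proposition 3.2(2) and Corollary 4.3 show that $\pi_0$ and $\pi_{1/2}$ are distinguished. For the other classes, $\pi_{-\xi}=\bar\pi_\xi^\vee$. Apply (I1) and (I2). ∎

**Example 5.1.** Let $\pi$ have parameter $1\oplus1\oplus z\bar z^2\oplus z^2\bar z$. It is Galois invariant with $k(\pi)=1$. Its tableau has rows $(0,0)$ and $(1,2)$. Applying $f_0^{\max}$ gives rows $(0,1)$ and $(1,2)$. This is the tableau of $z\oplus\bar z\oplus z\bar z^2\oplus z^2\bar z$, which has $k=2$. By Lemma 4.2, $\pi$ is not $\mathrm U(3,1)$-distinguished.

## 6. Proof of Theorem A

Now $H=\mathrm{GL}_n(\mathbb R)$.

### Necessity

For $\alpha\in\frac12\mathbb Z$, let $\chi[\alpha,h]$ be the character $(\det/|\det|)^{2\alpha+h-1}$ of $G_h$. Its tableau is the column $\alpha,\dots,\alpha+h-1$. Its exponent is odd exactly when $h$ is bad for the class of $\alpha$.

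We use the following part of [PWZ, Theorem 2.3]. Write an irreducible unitary distinguished representation as a product of unitary characters and Stein complementary series. Then each character $(\det/|\det|)^j$ with $j$ odd occurs an even number of times.

**Lemma 6.1.** *Let $\pi$ be irreducible and distinguished, and suppose $\pi_0\times\pi_{1/2}$ is a product of characters $\chi[\alpha,h]$. Then each $\chi[\alpha,h]$ with $h$ bad occurs an even number of times.*

*Proof.* For each $\xi\ne0,\frac12$ that occurs, choose $\alpha_\xi\in\xi$ below all entries of $P_\xi(\pi)$. We can arrange that $s_\xi=\alpha_\xi-\alpha_{-\xi}$ has $|\operatorname{Re}s_\xi|\le\frac12$. Note that $s_\xi\neq0$.

By Lemma 4.2, we may assume that $P_\xi(\pi)$ is the highest weight tableau, whose $j$-th row is filled with $\alpha_\xi+j-1$. Then $\pi_\xi$ is the product, over its column lengths $h$, of the characters
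$$(\det/|\det|)^{\alpha_\xi+\alpha_{-\xi}+h-1}\,|\det|^{s_\xi}\quad\text{of }G_h.$$
Indeed, this product is irreducible, and by (T3) its tableaux have the required shape and entries.

Let $\tau_\xi$ be the same product with $s_\xi$ replaced by $-\bar s_\xi$. Then $\tau_{-\xi}=\bar\tau_\xi^\vee$, so $\pi\times\prod_\xi\tau_\xi$ is distinguished by (I2). After reordering, this is a product of unitary characters and Stein complementary series. So it is irreducible and unitary. Since $s_\xi\ne0$, its factors of the form $(\det/|\det|)^j$ are exactly those of $\pi_0\times\pi_{1/2}$. Apply [PWZ]. ∎

**Lemma 6.2.** *Let $T$ have row lengths $\lambda_h$ and entries in $\alpha+\mathbb Z_{\ge0}$, where $\alpha\in\frac12\mathbb Z$. Suppose $e_iT=0$ for all $i\ge\alpha+1$. Let $\nu_h$ be the number of entries equal to $\alpha+h$. Then*
$$\pi_T=\prod_{h\ge1}\chi[\alpha,h]^{\times(\lambda_h-\nu_h)}\times\chi[\alpha+1,h]^{\times(\nu_h-\lambda_{h+1})}.$$

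*Proof.* By the multiplicity-free branching rule from $\mathfrak{gl}_N$ to $\mathfrak{gl}_{N-1}$, we have $\lambda_h\ge\nu_h\ge\lambda_{h+1}$, and $T$ is determined by $\lambda$ and $\nu$.

The product on the right is irreducible and symmetric, and it has the same entries as $T$. Its shape is $\lambda$ by (T3). It is killed by $E_i$ for $i\geq\alpha+1$, because each factor is. By (T2), its tableau is $T$. ∎

*Proof of Theorem A(2).* Use Lemma 4.2 to raise $P_0(\pi)$ and $P_{1/2}(\pi)$ to highest weight tableaux. Then $\nu_h=\lambda_{h+1}$ in Lemma 6.2. Lemma 6.1 shows that $\lambda_h-\lambda_{h+1}$, the number of columns of length $h$, is even for bad $h$. ∎

*Proof of necessity in Theorem A(3).* Suppose that $\pi$ is distinguished, and that $T=P_\xi(\pi)$ has distinct entries and a column of bad length $h$. Raise the tableau of the other self-paired class to highest weight. As in Corollary 4.3, we may assume that the entries of $T$ are consecutive, say $\alpha,\dots,\alpha+m-1$. Relabel them $1,\dots,m$, and let $\lambda$ be the shape of $T$.

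For $1\le j\le m$, let $T_j$ be obtained from $T$ by replacing each entry $\le j$ by its row number. This is the highest weight element of the $\mathfrak{gl}_j$-crystal through $T$. So it is reached from $T$ by operators $e_i^{\max}$.

Let $\nu(j)$ be the RSK shape of the reading word of $T_j$ with the letters $1$ deleted. Raising $T_j$ by the operators $e_i^{\max}$ with $i\ge2$ leads to the tableau of Lemma 6.2 with $\nu=\nu(j)$. By Lemmas 4.2 and 6.1,
$$\lambda_h-\nu_h(j)\ \text{ is even for all }j.\tag{6.1}$$

Put $\nu(0)=\lambda$. We claim that $|\nu_h(j+1)-\nu_h(j)|\le1$ for $0\le j<m$. Let $t$ be the row of $T$ containing $j+1$.

* If $t\ge2$, then $T_{j+1}=e_t\cdots e_jT_j$, where the product is empty if $t=j+1$. These operators preserve the shape of the subword of letters $\geq2$. So $\nu(j+1)=\nu(j)$.
* If $t=1$, the word defining $\nu(j+1)$ is obtained from the previous word by deleting one letter. By Greene's theorem, each partial sum $\nu_1+\dots+\nu_l$ drops by $0$ or $1$. So $\nu_h$ changes by at most $1$.

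Finally, $\nu_h(m)=\lambda_{h+1}<\lambda_h=\nu_h(0)$. Hence $\lambda_h-\nu_h(j)=1$ for some $j$. This contradicts (6.1). ∎

### Sufficiency

It remains to prove Theorem A(1). By (I1), (I2) and Corollary 4.3, it suffices to treat $\pi_T$, where $T$ is a standard tableau with no bad column and with entries in $\mathbb Z$ or $\frac12+\mathbb Z$.

The word of $\pi_T$ is an involution whose fixed points are the diagonal pairs. By Schützenberger's theorem, the number of fixed points equals the number of odd columns of $T$.

If the entries lie in $\frac12+\mathbb Z$, all columns are even. Then $n$ is even and there is no diagonal pair, so Proposition 3.2(2) applies.

We may therefore assume that the entries are $1,\dots,n$ and all columns are odd. Such representations are twists of the $L_w$ by $(\det/|\det|)^{n+1}$. So Theorem D applies to them, with $\chi=\operatorname{sgn}(\det)^{n+1}$.

**Lemma 6.3.** *Let $T$ be standard with all columns odd. If $e_iT$ is nonzero and distinguished, then $T$ is distinguished.*

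*Proof.* Put $L=\pi_T$ and use the notation of (T4). Let $y$ be the involution of $L$, and let $f$ be its number of fixed points. Then $T$ has exactly $f$ columns. Suppose that $L$ is not distinguished.

We first show that $L'$ is not distinguished either. Its word is $s_iy$, where $s_i=(i\ \ i{+}1)$. If this is not an involution, then $L'$ is not symmetric. Otherwise $y$ commutes with $s_i$. Since $e_iT\neq0$, the letter $i$ precedes $i+1$ in $y$, so $y$ fixes both. Then $s_iy$ has $f-2$ fixed points and an increasing subsequence of length $f-1$. Its tableau thus has $f-2$ odd columns and at least $f-1$ columns in all. So it has an even column, and the necessity proved above shows that $L'$ is not distinguished.

By (T2), $E_i'E_iL$ is a nonzero multiple of $\pi_{e_iT}$. By Lemma 4.1, $\Theta L$ has a nonzero period $\psi$.

Let $J$ be the image of $\Delta'\to\Theta\Delta\to\Theta L$. By naturality of the counit, $J$ lies in the kernel of $\Theta L\to L$. Since $L'$ is the only simple quotient of $\Delta'$, (T4) shows that every composition factor of $J$ is $L$ or $L'$. Hence $\psi(J)=0$.

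So $M=\Theta L/J$ is distinguished, and it is a quotient of $\Theta\Delta/\Delta'=\Delta$. By Theorem D(3) and the table in §3, $M$ has a distinguished composition factor $\sigma$ with $k(\sigma)<k(L)$. The involution of $\sigma$ has more than $f$ fixed points, so its tableau has more than $f$ columns.

On the other hand, $\sigma$ is a subquotient of $V\otimes V^*\otimes L$. So its annihilator in the antiholomorphic copy of $U(\mathfrak g)$ contains that of $L$. By (T3), the first row of its tableau has length at most $f$. This is a contradiction. ∎

Fix a shape whose column lengths $h_1,h_2,\dots$ are all odd. The representation
$$\chi[1,h_1]\times\chi[1+h_1,h_2]\times\chi[1+h_1+h_2,h_3]\times\cdots$$
is distinguished by (I2), since each factor is trivial on real matrices. Its tableau is standard and has the given shape.

Any two standard tableaux of the same shape are connected by elementary dual Knuth moves. So it suffices to show that such a move preserves distinction.

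Let $T$ and $T'$ differ by a move on the entries $i,i+1,i+2$. They are the two elements of weight $(1,1,1)$ in a $\mathfrak{gl}_3$-crystal of highest weight $(2,1,0)$. After exchanging their names if necessary,
$$e_{i+1}e_iT=e_ie_{i+1}T'\ne0.$$
This highest weight element is joined to each of $e_iT$ and $e_{i+1}T'$ by a string with two elements. By Lemma 4.2, $e_iT$ is distinguished if and only if $e_{i+1}T'$ is.

By Lemmas 4.2 and 6.3, $T$ is distinguished if and only if $e_iT$ is, and $T'$ is distinguished if and only if $e_{i+1}T'$ is. So $T$ is distinguished if and only if $T'$ is. This proves Theorem A(1) and completes the proof of Theorem A(3). ∎
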